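\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,a4wide}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{coro}[defn]{Corollary}
\newtheorem{rk}[defn]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}

\title[Ricci expanders with nonnegative isotropic curvature]{Stability and uniqueness of Ricci expanders with nonnegative isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that expanding gradient Ricci solitons with nonnegative isotropic curvature are strictly stable in every dimension $n\geq4$. This answers a question of Deruelle, Ozuch and Schulze. We then show that every cone with positive isotropic curvature and simply connected link is smoothed out by exactly one such soliton, and that no other Type III Ricci flow with nonnegative isotropic curvature comes out of the cone. In dimension four, this covers every link $(\mathbb S^3,g_X)$ with $\Ric(g_X)>2g_X$.
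\end{abstract}
\maketitle

\section{Introduction}

Ricci solitons are the fixed points of the Ricci flow up to scaling and diffeomorphisms. The expanding ones describe how the flow leaves a conical singularity, and their stability governs whether it can do so in more than one way. We follow the conventions of \cite{De1}: a gradient Ricci soliton $(M^n,g,\nabla f)$ satisfies
\[
\nabla^2f=\Ric(g)+\frac{\epsilon}{2}g,
\]
and it is \emph{steady} if $\epsilon=0$ and an \emph{expander} if $\epsilon=1$. Manifolds are connected, except possibly links of cones.

\begin{defn}
\begin{itemize}
\item The weighted Lichnerowicz operator is $L:=-\Delta_f-2\Rm\ast$, where $\Delta_f:=\Delta+\nabla_{\nabla f}$ and $(\Rm\ast h)_{ij}:=\Rm_{iklj}h_{kl}$.
\item A soliton is strictly stable if $\int\langle Lh,h\rangle d\mu_f\geq c\int|h|^2d\mu_f$ for some $c>0$ and all compactly supported symmetric $2$-tensors $h$. Here $d\mu_f:=e^fd\mu(g)$.
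\item A metric has nonnegative isotropic curvature (WPIC) if
\[
K_{13}+K_{14}+K_{23}+K_{24}\geq2\Rm_{1234}
\]
for every orthonormal $4$-frame, the $K_{ij}$ being sectional curvatures. It is PIC if this inequality is strict, and WPIC1 if its product with $\R$ is WPIC.
\end{itemize}
\end{defn}

Deruelle \cite{De1} showed that strict stability implies dynamical stability, and that expanders with nonnegative curvature operator are strictly stable. Strict stability is also known under nonnegative sectional curvature (see \cite{DOS}) and for asymptotically conical K\"ahler expanders \cite{LT}. The WPIC1 case has been announced by Lavoyer, as reported in \cite{DOS}. In the other direction, Deruelle, Ozuch and Schulze \cite{DOS} exhibit an unstable asymptotically conical expander, and prove that instability always produces several Ricci flows coming out of the same cone. With the uniqueness of the flow through isolated singularities in view, they ask whether WPIC expanders are stable \cite[Question 1.1]{DOS}. Our first theorem answers this question.

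\begin{theo}\label{theo-stab}
Let $(M^n,g,\nabla f)$, $n\geq4$, be a steady or expanding gradient Ricci soliton which is WPIC. Then, for every compactly supported symmetric $2$-tensor $h$,
\[
\int_M\langle Lh,h\rangle\,d\mu_f\geq\epsilon\,c_n\int_M|h|^2d\mu_f,
\]
where $c_4=5/4$, $c_5=7/4$ and $c_n=n/2$ for $n\geq6$. In particular, WPIC expanders are strictly stable.
\end{theo}

Neither completeness nor a curvature bound is needed. The constant $n/2$ is attained by the Gaussian soliton. By \cite[Theorem 1.2]{De1}, complete WPIC expanders with bounded curvature and quadratically growing potential are therefore dynamically stable. For steady solitons we obtain the following.

\begin{coro}\label{coro-steady}
A complete non flat steady gradient Ricci soliton which is WPIC, has irreducible holonomy and whose curvature tends to zero at infinity is strictly stable.
\end{coro}

In a second part, we solve the corresponding nonlinear problem. Let $(X^{n-1},g_X)$ be closed, and let $\gamma:=dr^2+r^2g_X$ be the cone metric on $\mathcal C:=(0,\infty)\times X$. Expanders asymptotic to $\gamma$ are defined in Section \ref{sec-ac}.

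\begin{theo}\label{theo-class}
Let $n\geq4$.
\begin{enumerate}
\item If $\gamma$ is WPIC and $X$ is connected and simply connected, there is a WPIC expander asymptotic to $\gamma$ and diffeomorphic to $\R^n$.
\item If $\gamma$ is PIC, there is at most one WPIC expander asymptotic to $\gamma$, and there is none unless $X$ is connected and simply connected.
\end{enumerate}
\end{theo}

Uniqueness persists without assuming self-similarity. We say that a complete Ricci flow $(M,g(t))_{t\in(0,T]}$ \emph{comes out of} $\gamma$ if there is an open embedding $\iota:\mathcal C\to M$ such that $\iota^*g(t)\to\gamma$ in $C^\infty_{loc}$ as $t\to0$, the sets $\Omega_s:=M\setminus\iota(\{r>s\})$ are compact, and $\diam_{g(t)}\Omega_{\sqrt t}\leq C\sqrt t$.

\begin{theo}\label{theo-flow}
Let $\gamma$ be a PIC cone of dimension $n\geq4$. Any complete WPIC Ricci flow with $|\Rm|\leq C/t$ which comes out of $\gamma$ is the self-similar flow of the expander given by Theorem \ref{theo-class}.
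\end{theo}

A four-dimensional cone is WPIC if and only if its Ricci curvature is nonnegative, and it is PIC if and only if $\Ric(g_X)>2g_X$. Hence:

\begin{coro}
Every cone over $\mathbb S^3$ with nonnegative Ricci curvature is the asymptotic cone of a strictly stable WPIC expander on $\R^4$. If $\Ric(g_X)>2g_X$, this expander generates the only complete WPIC Ricci flow with $|\Rm|\leq C/t$ coming out of the cone.
\end{coro}

Expanders coming out of cones with nonnegative curvature operator were built by Schulze and Simon \cite{SS} and classified by Deruelle \cite{De2}. Chan, Lee and Peachey \cite{CLP} treated WPIC1 cones. See also \cite{CLL} for weak stability under almost WPIC1 curvature, and \cite{FLS} for uniqueness of flows with nonnegative sectional curvature. For four-dimensional cones, the curvature conditions in these works force the link to have sectional curvature at least $1$. Bamler and Chen \cite{BC} proved existence for all cones over $\mathbb S^3$ with nonnegative scalar curvature, by a degree theory which gives neither uniqueness nor stability.

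\begin{rk}
We do not claim uniqueness when the cone is only WPIC, nor among solutions which are not WPIC. If $\gamma$ is PIC and $X$ is connected, uniqueness shows that $\pi_1(X)$ acts isometrically on the expander associated to the universal cover of $X$. The quotient is an orbifold expander asymptotic to $\gamma$.
\end{rk}

We now describe the strategy. Let $\lambda$ be the largest eigenvalue of $\Rm\ast$ on symmetric $2$-tensors, and let $R$ be the scalar curvature. As in \cite{De1}, the Hardy inequality of Munteanu and Wang \cite{MW} gives stability as soon as $2\lambda\leq R$. We show that WPIC implies this inequality if $n\geq6$. The implication is false for $n=4$ and $n=5$. There we use a second Hardy inequality, built from a function of the curvature. This is $R$ itself if $n=5$, as in the three-dimensional estimate of Anderson and Chow \cite{AC}, and it is a determinant if $n=4$. The algebraic inequalities of Section \ref{sec-alg} are the main new ingredient. Theorem \ref{theo-class} is then proved by the continuity method of \cite{De2}, with a compactness argument inspired by \cite{BC}. The tensor used to detect self-similarity in Theorem \ref{theo-flow} comes from \cite{DSS,CLP}.

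\section{Algebraic estimates}\label{sec-alg}

In this section $\Rm$ is a WPIC algebraic curvature tensor. If $h$ is diagonal in an orthonormal basis, with eigenvalues $h_i$, then
\[
\langle\Rm\ast h,h\rangle=2\sum_{i<j}K_{ij}h_ih_j,\qquad R=2\sum_{i<j}K_{ij}.
\]
Changing the sign of one vector of a $4$-frame and averaging gives
\[
I_{ij|kl}:=K_{ik}+K_{il}+K_{jk}+K_{jl}\geq0
\]
for distinct $i,j,k,l$. We view $c=ij|kl$ as the $4$-cycle with edges $ik,il,jk,jl$ in the complete graph on $\{1,\dots,n\}$.

When $n=4$, write the curvature operator on $\Lambda^+\oplus\Lambda^-$ as $\left(\begin{smallmatrix}A&B\\B^T&C\end{smallmatrix}\right)$, normalized so that $\tr A=\tr C=R/4$. Put
\[
P:=(\tr A)\Id-A,\qquad P':=(\tr C)\Id-C.
\]
Then WPIC means $P,P'\geq0$, and PIC means $P,P'>0$ \cite{H3}. Let $A^\#$ be the cofactor matrix of $A$, and define
\[
N:=A^2+2A^\#+BB^T,\qquad S:=(\tr N)\Id-N,\qquad \mathcal H:=\tr(P^{-1}S).
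\]
Define $S'$ and $\mathcal H'$ in the same way from $(C,B^T)$.

\begin{prop}\label{prop-alg}
\begin{enumerate}
\item If $n\geq6$, then $2\lambda\leq R$.
\item If $n=5$ and $R>0$, then $2\lambda\leq\frac12R+|\Ric|^2/R$.
\item If $n=4$ and $\Rm$ is PIC, then $2\lambda\leq\frac14(R+\mathcal H+\mathcal H')$.
\end{enumerate}
\end{prop}

\subsection{Dimension at least six}

For a cycle $c=ij|kl$, let $p,q$ range over the $n-4$ remaining indices, and set
\[
w_c:=(h_i+h_j-h_k-h_l)^2+\sum_ph_p^2+\frac{2}{(n-4)(n-5)}\sum_{p\neq q}h_ph_q.
\]
The last coefficient lies in $(0,1]$, so $w_c\geq0$. The cycles containing the edge $13$ are the cycles $1j|3l$, where $(j,l)$ is an ordered pair of distinct indices outside $\{1,3\}$. Put $m=n-2$, $T=\sum_jh_j^2$ and $U=\sum_{j\neq l}h_jh_l$, with the same range of indices. Summing the three terms of $w_c$ over these cycles gives respectively
\[
m(m-1)(h_1-h_3)^2+2(m-1)T-2U,\qquad(m-1)(m-2)T,\qquad2U.
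\]
The total is $m(m-1)(|h|^2-2h_1h_3)$. Therefore
\[
(n-2)(n-3)\Big(\frac R2|h|^2-\langle\Rm\ast h,h\rangle\Big)=\sum_cw_cI_c\geq0.\qed
\]

\subsection{Dimension four}

Let $h$ be diagonal with $|h|=1$, and set
\begin{align*}
t&=\tfrac12(h_1+h_2+h_3+h_4),&x_1&=\tfrac12(h_1+h_2-h_3-h_4),\\
x_2&=\tfrac12(h_1-h_2+h_3-h_4),&x_3&=\tfrac12(h_1-h_2-h_3+h_4).
\end{align*}
Then $t^2+|x|^2=1$. Below, $(a,b,c)$ runs over the cyclic permutations of $(1,2,3)$, and $y_a:=tx_a-x_bx_c$. We have
\[
2(h_1h_2+h_3h_4)=t^2+x_1^2-x_2^2-x_3^2,\qquad h_1h_2-h_3h_4=y_1.
\]
In the bases $(e_{12}\pm e_{34})/\sqrt2$, $(e_{13}\pm e_{42})/\sqrt2$, $(e_{14}\pm e_{23})/\sqrt2$ of $\Lambda^\pm$, we also have $A_{11}+C_{11}=K_{12}+K_{34}$ and $2B_{11}=K_{12}-K_{34}$. The analogous formulas hold for the other two indices. Hence
\[
\langle\Rm\ast h,h\rangle=\frac R4-\sum_a(P_{aa}+P'_{aa})x_a^2+2\sum_aB_{aa}y_a.
\]
By symmetry between $\Lambda^+$ and $\Lambda^-$, it suffices to prove
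\begin{equation}\label{eq-4a}
\frac R4-2\sum_aP_{aa}x_a^2+2\sum_aB_{aa}y_a\leq\frac R8+\frac{\mathcal H}4.
\end{equation}

Let $\varphi_a$ be an orthonormal eigenbasis of $A$, with eigenvalues $A_a$. The eigenvalues of $P$ are $p_a=A_b+A_c$, and
\begin{equation}\label{eq-S}
S(\varphi_a,\varphi_a)=A_b^2+A_c^2+2A_ap_a+|B^T\varphi_b|^2+|B^T\varphi_c|^2.
\end{equation}
Since $2(A_b^2+A_c^2)=p_a^2+(p_b-p_c)^2$ and $\tr P=R/2$, we get
\[
\mathcal H=\frac34R+\frac E2+\sum_a\Big(\frac1{p_b}+\frac1{p_c}\Big)|B^T\varphi_a|^2,\qquad E:=\sum_a\frac{(p_b-p_c)^2}{p_a}.
\]
The last sum in $\mathcal H$ is at least $4\tr(B^T\hat P^{-1}B)$, where $\hat P:=(\tr P)\Id-P$. Moreover,
\[
2\sum_aB_{aa}y_a\leq\tr(B^T\hat P^{-1}B)+\sum_a\hat P_{aa}y_a^2.
\]
So \eqref{eq-4a} follows from
\begin{equation}\label{eq-4b}
8\sum_aP_{aa}(y_b^2+y_c^2-2x_a^2)\leq\tr P+E.
\end{equation}
The diagonal of $P$ is a convex combination of permutations of $(p_1,p_2,p_3)$, and $E$ is symmetric in the $p_a$. We may thus assume $P_{aa}=p_a$. With $\kappa_a:=2(x_c^2-x_b^2)$,
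\[
E\geq\sum_a\big(2\kappa_a(p_b-p_c)-\kappa_a^2p_a\big)=\sum_ap_a\big(4x_b^2+4x_c^2-8x_a^2-4(x_b^2-x_c^2)^2\big).
\]
Now \eqref{eq-4b} is a consequence of the following identity, valid when $t^2+|x|^2=1$:
\[
1+4x_b^2+4x_c^2+8x_a^2-4(x_b^2-x_c^2)^2-8(y_b^2+y_c^2)=(2t^2-2x_a^2-1)^2+16(tx_a+x_bx_c)^2.
\]
To check it, use $y_b^2+y_c^2=(t^2+x_a^2)(x_b^2+x_c^2)-4tx_1x_2x_3$. \qed

\subsection{Dimension five}

Scale so that $R=4$, and diagonalize an eigentensor for $\lambda$. Let $K=(K_{ij})$ be the resulting symmetric $5\times5$ matrix with zero diagonal. Put $\one=(1,\dots,1)$ and $\sigma:=\frac12K\one$, so that $\sum\sigma_i=2$ and $2|\sigma|\leq|\Ric|$. Let $h\in\R^5$ be a unit eigenvector for the largest eigenvalue $1+\mu$ of $K$, and let $H:=\sum h_i$. As $\lambda\leq1+\mu$, it suffices to prove
\begin{equation}\label{eq-5}
\mu\leq\tfrac12|\sigma|^2.
\end{equation}
We have $(1+\mu)H=2\langle\sigma,h\rangle$. If $H^2\geq2$, this gives $1+\mu\leq\sqrt2|\sigma|\leq1+\frac12|\sigma|^2$. We therefore assume $H^2<2$.

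\medskip\noindent\emph{Step 1: decomposition of $K$.} Put $s_v=\one-2e_v$ and $s_{ij}=\one-2e_i-2e_j$. The matrices
\[
\mathsf A_{ij}=2(e_ie_j^T+e_je_i^T),\qquad\mathsf C_v=s_vs_v^T-\Id,\qquad\mathsf D_{ij}=\Id-s_{ij}s_{ij}^T
\]
have zero diagonal and $R=4$. The quantity $I_c$ equals:
\begin{itemize}
\item $2$ on the six cycles containing the edge $ij$, for $\mathsf A_{ij}$;
\item $4$ on the three cycles avoiding $v$, for $\mathsf C_v$;
\item $4$ on the three cycles $ij|kl$, for $\mathsf D_{ij}$.
\end{itemize}
It vanishes on all other cycles. We claim that, after relabelling, one of the following holds.
\begin{itemize}
\item[(I)] $K$ is a convex combination of the $\mathsf C_v$ and the $\mathsf D_{ij}$.
\item[(II)] $K$ is a convex combination of $\mathsf A_{12}$ and the $\mathsf C_j,\mathsf D_{1j},\mathsf D_{2j}$ with $j\in\{3,4,5\}$.
\end{itemize}

The ten matrices in (II) form the basis dual to the linear forms $K_{12}-R/4$ and $I_c/4$, where $c$ runs over the nine cycles not containing the edge $12$. So (II) holds if $K_{12}\geq1$. Suppose now that $K_{ij}\leq1$ for all $i,j$. The map $K\mapsto(I_c)_c$ is injective, because $\sum_cI_c=3R$ and
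\begin{equation}\label{eq-edge}
\sum_{c\ni ij}I_c=4K_{ij}+R.
\end{equation}

Let $\Pi$ be the set of the six ways of splitting the complete graph on five vertices into two pentagons. Call $ij|kl$ incident to a splitting if the edges $ij$ and $kl$ lie in different pentagons. Each splitting is incident to five cycles, which cover every edge twice. The symmetric group acts transitively on cycles and $2$-transitively on $\Pi$. Incidence therefore identifies the fifteen cycles with the edges of the complete graph on $\Pi$, and the weights $I_c/4\geq0$ add up to $1$ at each vertex of $\Pi$.

The fifteen matrices $\mathsf C_v,\mathsf D_{ij}$ give the fifteen perfect matchings of $\Pi$. The support of $\mathsf A_{ij}$ is either a hexagon or two triangles. It is not a hexagon, since $\mathsf A_{ij}$ would then be the mean of two matrices with entries $\pm1$ off the diagonal. So the $\mathsf A_{ij}$ give the ten pairs of disjoint triangles. By \eqref{eq-edge}, the total weight of the edges joining the two triangles of $\mathsf A_{ij}$ is $2-K_{ij}\geq1$.

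Edmonds' theorem \cite{Ed} states that nonnegative edge weights, with total $1$ at each vertex and total at least $1$ on the edges leaving any odd set of vertices, are a convex combination of perfect matchings. This gives (I).

\medskip\noindent\emph{Step 2: a dual formulation.} Put $\alpha_v:=\langle s_v,h\rangle^2-2$ and $u_{ij}:=\langle s_{ij},h\rangle$. For $K=\mathsf A_{12}$, $\mathsf C_v$, $\mathsf D_{ij}$, the pair $(\langle Kh,h\rangle-1,\sigma)$ equals respectively
\[
(4h_1h_2-1,\ e_1+e_2),\qquad(\alpha_v,\ \one-3e_v),\qquad(-u_{ij}^2,\ e_i+e_j).
\]
For $\zeta\in\R^5$ put $T:=\sum\zeta_i$, and consider the conditions
\[
(\mathsf A)\ \ \zeta_1+\zeta_2\geq4h_1h_2-1,\qquad(\mathsf C_v)\ \ T-3\zeta_v\geq\alpha_v,\qquad(\mathsf D_{ij})\ \ \zeta_i+\zeta_j\geq-u_{ij}^2.
\]
If $\zeta$ satisfies those corresponding to the matrices listed in (I), respectively (II), then
\[
\mu\leq\langle\sigma,\zeta\rangle\leq\tfrac12|\sigma|^2+J(\zeta)-\tfrac25,\qquad J(\zeta):=\tfrac25T-\tfrac1{10}T^2+\tfrac12|\zeta|^2.
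\]
The second inequality is Young's inequality for the components of $\sigma$ and $\zeta$ orthogonal to $\one$. It remains to find such a $\zeta$ with $J(\zeta)\leq\frac25$. Note that $J$ is convex.

Relabel so that $\alpha:=\alpha_5\leq3$ is the largest of the $\alpha_v$ for which $\mathsf C_v$ is listed. Write $u_j:=u_{j5}$.

\medskip\noindent\emph{Step 3: elementary inequalities.} For distinct $i,j,k\leq4$,
\begin{align}
&\alpha_j\leq2-\alpha,\qquad\alpha_j\leq3-\tfrac32\alpha,\label{i1}\\
&u_i^2+u_j^2+u_k^2\geq\max\{\alpha,\ 2\alpha-\tfrac95\},\label{i2}\\
&u_i^2+u_j^2\geq\tfrac53(\alpha-\tfrac32),\label{i3}\\
&4h_1h_2-1\leq\min\{\tfrac13(4-\alpha),\ \tfrac14(7-2\alpha)\},\label{i4}\\
&\alpha_i+\alpha_j+\alpha<0,\qquad\alpha_j+\alpha\leq u_j^2,\qquad\sqrt2|u_j|\geq\alpha-\tfrac32.\label{i5}
\end{align}
Indeed, $\langle s_5,h\rangle^2+\kappa\langle b,h\rangle^2$ is at most the larger root $\Lambda$ of
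\[
\Lambda^2-(5+\kappa|b|^2)\Lambda+\kappa\big(5|b|^2-\langle s_5,b\rangle^2\big).
\]
Together with the Cauchy--Schwarz inequality, the rows of the following table give \eqref{i1}--\eqref{i4}, in this order.
\[
\begin{array}{c|c|c|c}
b&|b|^2&\langle s_5,b\rangle&(\kappa,\text{ upper bound for }\Lambda)\\\hline
s_j&5&1&(1,6),\quad(2/3,16/3)\\
s_5-\frac23(e_i+e_j+e_k)&7/3&3&(-3,2),\quad(-3/2,29/10)\\
s_5-e_i-e_j&3&3&(-6/5,7/2)\\
e_1+e_2&2&2&(3,9),\quad(2,15/2)
\end{array}
\]

The first inequality in \eqref{i5} holds because $\sum_v\alpha_v=H^2-6<-4$ and $\alpha_v\geq-2$. For the second, let $\omega=h_j+h_5$ and $\beta=H-\omega$. Using $4\geq2\omega^2+2(h_j-h_5)^2+\frac43\beta^2$, we find $u_j^2-\alpha_j-\alpha\geq\frac13(\beta-3\omega)^2$. For the third, let $z=\langle s_5,h\rangle$ and $w=\sqrt2|u_j|<5$. We have $\frac14(z-u_j)^2+\frac1{16}(z+u_j)^2\leq|h|^2=1$ and $6zu_j\leq w(z^2+\frac92)$. Hence
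\[
(5-w)z^2\leq16+\tfrac92w-\tfrac52w^2=(5-w)(w+\tfrac72)-\tfrac32(1-w)^2,
\]
so that $\alpha+2=z^2\leq w+\frac72$.

In case (I) we are still free to relabel $1,\dots,4$. Suppose that $0<a\leq\alpha/2$ and $3a\leq\max\{\alpha,2\alpha-\frac95\}$. By \eqref{i2}, at most two indices $j\leq4$ have $u_j^2<a$. By \eqref{i5}, these satisfy $\alpha_j\leq-\alpha/2$, and at least three indices $j\leq4$ satisfy $\alpha_j\leq-\alpha/2$. We can thus arrange that
\begin{equation}\label{eq-label}
\alpha_1,\alpha_2\leq-\alpha/2,\qquad u_3^2,u_4^2\geq a.
\end{equation}

\medskip\noindent\emph{Step 4: the range $\alpha\leq8/5$.} In case (II), let $\nu=\frac16\max\{\alpha-1,0\}\in[0,\frac1{10}]$, and take
\[
\zeta=(\tfrac12-\nu,\ \tfrac12-\nu,\ 5\nu-\tfrac12,\ 5\nu-\tfrac12,\ \nu-\tfrac12).
\]
Condition $(\mathsf A)$ follows from \eqref{i4} if $\nu>0$, and from $4h_1h_2\leq2$ if $\nu=0$. The sums in $(\mathsf D_{1j})$ and $(\mathsf D_{2j})$ are nonnegative. Next, $T-3\zeta_5=1+6\nu\geq\alpha$. For $j=3,4$, \eqref{i1} gives $T-3\zeta_j=1-6\nu\geq\min\{\alpha,2-\alpha\}\geq\alpha_j$. Finally, $J=\frac25$ at $\nu=0$ and $J=\frac{48}{125}$ at $\nu=\frac1{10}$, so $J\leq\frac25$ by convexity.

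In case (I), take $\zeta=0$ if $\alpha\leq0$. Otherwise let $a=\alpha/4$, and arrange \eqref{eq-label} together with $\alpha_3\leq\alpha_4$. Put $a'=\frac13\max\{\alpha_4-a,0\}\in[0,a]$ and
\[
\zeta=(a,a,a',-a',-a),\qquad T=a.
\]
Conditions $(\mathsf C_4)$ and $(\mathsf C_5)$ hold by construction. Conditions $(\mathsf C_1)$, $(\mathsf C_2)$ and $(\mathsf D_{35})$ follow from \eqref{eq-label}. If $a'=0$, then $(\mathsf C_3)$ holds as $\alpha_3\leq\alpha_4\leq a$, and $(\mathsf D_{45})$ follows from \eqref{eq-label}. If $a'>0$, then \eqref{i5} gives
\[
\alpha_3<-\alpha-\alpha_4<a-3a',\qquad u_4^2\geq\alpha+\alpha_4\geq a+a',
\]
which are $(\mathsf C_3)$ and $(\mathsf D_{45})$. All other sums $\zeta_i+\zeta_j$ are nonnegative.

Here $J=\frac25a+\frac75a^2+a'^2$. If $a\leq\frac14$, then $J\leq\frac14$ because $a'\leq a$. If $\frac14\leq a\leq\frac25$, then $a'\leq\frac13(2-5a)$ by \eqref{i1}, and convexity in $a$ gives $J\leq\frac{48}{125}$.

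\medskip\noindent\emph{Step 5: the range $\alpha\geq8/5$.} Let $x=\alpha-\frac52\in[-\frac9{10},\frac12]$. Put $(\vartheta,\tau)=(\frac12x^2,0)$ if $x\geq0$, and $(\vartheta,\tau)=(0,\frac12x^2)$ if $x\leq0$. Note that $\vartheta\leq\frac18$. Define
\[
T=-\tfrac12-x-\vartheta,\qquad a=\tfrac13(\alpha-T)=1+\tfrac23x+\tfrac13\vartheta,\qquad m=T+a=\tfrac12-\tfrac13x-\tfrac23\vartheta>0.
\]
Then $0<a\leq\alpha/2$ and $3a\leq2\alpha-\frac95$, so in case (I) we arrange \eqref{eq-label}. In both cases we may assume $|u_1|\leq|u_2|$. Take
\[
\zeta=(\zeta_1,\zeta_2,0,0,-a),\qquad\zeta_1=\max\{\tfrac m2,\ a-u_1^2\},\qquad\zeta_2=m-\zeta_1.
\]
Its entries add up to $T$. By \eqref{i5}, $u_1^2\geq\frac12(1+x)^2=\tau-T$, that is, $a-u_1^2\leq m-\tau$. Hence
\[
0\leq\zeta_2\leq m/2,\qquad\zeta_1^2+\zeta_2^2\leq(m-\tau)^2+\tau^2.
\]
We check the required conditions.
\begin{itemize}
\item $(\mathsf C_5)$ is an equality. Conditions $(\mathsf C_3)$ and $(\mathsf C_4)$ follow from the first bound in \eqref{i1} if $x\leq0$, and from the second if $x\geq0$.
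\item $(\mathsf D_{ij})$ for $i,j\leq4$ and $(\mathsf D_{15})$ are clear. So is $(\mathsf D_{25})$ if $\zeta_1=m/2$. Otherwise $(\mathsf D_{25})$ reads $u_1^2+u_2^2\geq\frac32+\frac53x+\frac43\vartheta$, which follows from \eqref{i3}.
\item In case (II), $(\mathsf A)$ follows from \eqref{i4}. Indeed $m=\frac13(4-\alpha)$ if $x\leq0$, and $m\geq\frac12-\frac x2=\frac14(7-2\alpha)$ if $x\geq0$.
\item In case (I), $(\mathsf D_{35})$ and $(\mathsf D_{45})$ follow from \eqref{eq-label}. Since $T-\frac32m=-\alpha/2$, so does $(\mathsf C_2)$, and so does $(\mathsf C_1)$ when $\zeta_1=m/2$. If $\zeta_1=a-u_1^2$, then $T-3\zeta_1=2T-\alpha+3u_1^2\geq u_1^2-\alpha\geq\alpha_1$ by \eqref{i5}.
\end{itemize}
Finally, expanding $\frac25T-\frac1{10}T^2+\frac12\big(a^2+(m-\tau)^2+\tau^2\big)$ gives
\[
J(\zeta)\leq\frac25+\frac{x^2}{180}\cdot\begin{cases}45x^2+30x-13&\text{if }-\frac9{10}\leq x\leq0,\\(2x-1)(4x+13)&\text{if }0\leq x\leq\frac12.\end{cases}
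\]
Both polynomials are nonpositive on their intervals. This proves \eqref{eq-5} and completes the proof of Proposition \ref{prop-alg}. \qed

\section{Linear stability}

Define an exponent $p$ and a function $F$ of the curvature by
\[
(p,F):=\begin{cases}(1,R)&\text{if }n\geq6,\\(2,R)&\text{if }n=5,\\\big(4,(\det P\det P')^{1/6}\big)&\text{if }n=4.\end{cases}
\]
Note that $c_n=\frac n{2p}+1-\frac1p$.

\begin{prop}\label{prop-key}
Let $g(t)$ be a WPIC Ricci flow with $F>0$. Then
\begin{equation}\label{eq-key}
2\lambda\leq\frac Rp+\Big(1-\frac1p\Big)\frac{(\partial_t-\Delta)F}F.
\end{equation}
On a WPIC gradient soliton with $F>0$, the same holds with $(\partial_t-\Delta)F$ replaced by $-\Delta_fF-\epsilon F$.
\end{prop}

\begin{proof}
If $n\geq5$, this is Proposition \ref{prop-alg} together with $(\partial_t-\Delta)R=2|\Ric|^2$. If $n=4$, Hamilton's equations \cite{H2} read $(\partial_t-\Delta)P=2S$ and $(\partial_t-\Delta)P'=2S'$ in evolving orthonormal frames. Since $F$ is a concave function of $(P,P')$, we get $(\partial_t-\Delta)F\geq\frac13(\mathcal H+\mathcal H')F$, and Proposition \ref{prop-alg} applies. On a soliton, $\partial_t-\Delta$ acts on the curvature, and hence on $F$, as $-\Delta_f-\epsilon$.
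\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-stab}]
We prove the slightly stronger inequality
\begin{equation}\label{eq-strong}
\int\langle Lh,h\rangle\,d\mu_f\geq\int\Big(\epsilon c_n|h|^2+\frac1p|\nabla h+df\otimes h|^2\Big)d\mu_f.
\end{equation}
For any smooth function $\phi>0$, an integration by parts gives
\begin{equation}\label{eq-hardy}
\int|\nabla h|^2d\mu_f=\int\Big(-\frac{\Delta_f\phi}\phi|h|^2+\phi^2|\nabla(h/\phi)|^2\Big)d\mu_f.
\end{equation}
Recall that $-\Delta_fe^{-f}=(R+\epsilon n/2)e^{-f}$. Suppose first that $F>0$. Add $1/p$ times \eqref{eq-hardy} for $\phi=e^{-f}$ to $1-1/p$ times \eqref{eq-hardy} for $\phi=F$. Proposition \ref{prop-key} then gives \eqref{eq-strong}.

Suppose that $n\geq5$ and $R$ vanishes somewhere. Then $R\equiv0$ and $\Ric\equiv0$, by \eqref{eq-id} and the strong maximum principle. A Ricci flat WPIC metric is flat: its isotropic curvatures are nonnegative with mean zero, so its Weyl tensor vanishes. In this case \eqref{eq-hardy} for $\phi=e^{-f}$ suffices.

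For $n=4$ in general, add $\psi\Id$ to the curvature operator, where $\psi:=\delta e^{-f}$ and $\delta>0$. Denote the modified quantities by a tilde. Then $\tilde P=P+2\psi\Id>0$, and $\tilde S=S+(R\psi+6\psi^2)\Id$ by \eqref{eq-S}. Hence
\[
-\Delta_f\tilde P=\epsilon P+2S+2(R+2\epsilon)\psi\Id\geq\epsilon\tilde P+2\tilde S-12\psi^2\Id,
\]
and likewise for $\tilde P'$. Since $\tilde P,\tilde P'\geq2\psi\Id$, concavity gives
\[
-\Delta_f\tilde F\geq\Big(\epsilon+\frac13(\tilde{\mathcal H}+\tilde{\mathcal H}')-6\psi\Big)\tilde F.
\]
Apply Proposition \ref{prop-alg} to the modified tensor and use $\phi=\tilde F$. We obtain \eqref{eq-strong} up to an error $C\int\psi|h|^2d\mu_f$. As $h$ has compact support, we can let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-steady}]
As above, $R\not\equiv0$, so we can normalize $|\nabla f|^2+R=1$. Then \eqref{eq-hardy} for $\phi=e^{-f/2}$ gives $-\Delta_f\geq\frac14$. Since the curvature decays, the essential spectrum of $L$ lies in $[\frac14,\infty)$, as in \cite[Section 6]{De1}. If the soliton is not strictly stable, Theorem \ref{theo-stab} therefore provides $0\neq h\in L^2(d\mu_f)$ with $Lh=0$.

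For a cut-off function $\chi$ we have $\int\langle L(\chi h),\chi h\rangle d\mu_f=\int|\nabla\chi|^2|h|^2d\mu_f$. Letting $\chi\to1$ in \eqref{eq-strong}, we find that $e^fh$ is parallel. It is thus a multiple of $g$. But $L(e^{-f}g)=e^{-f}(Rg-2\Ric)$ has trace $(n-2)Re^{-f}\not\equiv0$, a contradiction.
\end{proof}

\section{Compactness}\label{sec-ac}

From now on, expanders are complete, $V:=\nabla f$, and $f$ is normalized by
\begin{equation}\label{eq-norm}
f=|\nabla f|^2+R+n/2,\qquad\text{so that}\qquad\Delta_ff=f.
\end{equation}
The associated Ricci flow is $g(t)=t\varphi_t^*g$, where $\varphi_t$ is generated by $-V/t$ and $\varphi_1=\Id$.

\begin{defn}
An expander asymptotic to $\gamma$ is an expander together with an open embedding $\iota:\mathcal C\to M$ such that $\iota_*(\frac12r\partial_r)=V$, the set $M\setminus\iota(\{r>1\})$ is compact, and $\iota^*g(t)$ extends smoothly to $t=0$ with value $\gamma$. Two of them are identified if there is an isometry intertwining the embeddings. We write $\mathcal E(\gamma)$ for the set of those which are WPIC.
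\end{defn}

On $\mathcal C$, the map $\varphi_t$ is the dilation $r\mapsto r/\sqrt t$. Hence $|\nabla^k(\iota^*g-\gamma)|=O(r^{-2-k})$ for all $k$, and $f\sim r^2/4$. Every expander whose curvature decays quadratically with derivatives is of this form \cite[Section 3.1]{CDS}. We usually omit $\iota$.

Let $\gamma_i\to\gamma$, meaning that the metrics on $X$ converge smoothly. Let $E_i\in\mathcal E(\gamma_i)$ and $E\in\mathcal E(\gamma)$. We write $E_i\to E$ if, for some $r_0$:
\begin{itemize}
\item there are diffeomorphisms $\Psi_i:M\to M_i$, with $\Psi_i\circ\iota=\iota_i$ on $\{r\geq r_0\}$, such that $\Psi_i^*(g_i,f_i)\to(g,f)$ in $C^\infty_{loc}$;
\item $\iota_i^*g_i(t)\to\iota^*g(t)$ in $C^\infty_{loc}(\{r\geq r_0\}\times[0,1])$.
\end{itemize}
Limits are unique by the Arzel\`a--Ascoli theorem.

By the strong maximum principle recalled in the appendix, if $\gamma$ is PIC then every $E\in\mathcal E(\gamma)$ is PIC. Its isotropic curvatures are then bounded below by $c/f$ for some $c>0$.

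\begin{prop}\label{prop-cpt}
If $\gamma_i\to\gamma$ and $E_i\in\mathcal E(\gamma_i)$, then a subsequence converges to an element of $\mathcal E(\gamma)$.
\end{prop}

\begin{proof}
All constants are independent of $i$, which we drop from the notation. Apply pseudolocality and the local derivative estimates (see the appendix) to $g(t)$, starting at a time $\tau\to0$. We obtain $r_0$ and uniform $C^\infty$ bounds for $\iota^*g(t)$ on compact subsets of $\{r\geq r_0\}\times[0,1]$. It remains to control the core $\Omega:=M\setminus\iota(\{r>r_0\})$.

By \eqref{eq-norm}, $f\leq C$ on $\partial\Omega$. Since $\Delta f=R+n/2\geq n/2$, we get $0\leq R\leq f\leq C$ on $\Omega$. We claim that
\begin{equation}\label{eq-Rm}
|\Rm|\leq C(n)(R+1).
\end{equation}
If $n\geq5$, the $I_c$ are nonnegative and add up to a multiple of $R$. They determine the $K_{ij}$, by \eqref{eq-edge} applied in five-dimensional coordinate subspaces. This gives \eqref{eq-Rm}.

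If $n=4$, the blocks $A$ and $C$ are controlled by $R$. For the Ricci tensor we use a computation from \cite{LNW}. Let $\rho_1\leq\dots\leq\rho_4$ be its eigenvalues, and let $\ell=\rho_1+\rho_2$. In an eigenbasis,
\[
2\sum_j(K_{1j}+K_{2j})\rho_j=\ell^2+I_{12|34}(\rho_3+\rho_4-\ell)+(\rho_3-\rho_4)^2\geq\ell^2.
\]
By \eqref{eq-id}, $\Delta_f\ell\leq-\ell-\ell^2$ in the barrier sense. Since $\ell\to0$ at infinity, evaluating at a negative minimum gives $\ell\geq-1$. This proves \eqref{eq-Rm}. By Shi's estimates, all derivatives of the curvature are then uniformly bounded.

Let $x\in\Omega$, $D=d(x,\partial\Omega)$ and $q=(1+d(x,\cdot)^2)^{1/2}$. By Laplacian comparison, $f-\delta q$ is strictly subharmonic in the barrier sense, for a uniform $\delta>0$. Its maximum over $\bar B(x,D)\subset\Omega$ is thus attained at distance $D$ from $x$. Hence $-\delta\leq C-\delta D$, and $D$ is bounded.

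It follows that $\Omega$ has bounded diameter. Its injectivity radius is bounded below, since this is true along $\partial\Omega$. The Cheeger--Gromov theorem now gives a convergent subsequence. The potentials converge by the soliton equation. The embeddings $\iota_i$ converge on $\{r\geq r_0\}$, so the approximating diffeomorphisms can be adjusted to intertwine them, after increasing $r_0$.
\end{proof}

\begin{prop}\label{prop-flat}
If $\gamma$ is flat, every element of $\mathcal E(\gamma)$ is the Gaussian soliton on $\R^n$. Thus $\mathcal E(\gamma)$ has one element if $X$ is the unit sphere, and none otherwise.
\end{prop}

\begin{proof}
Here $|\Ric|=O(f^{-2})$. By \eqref{eq-id}, $L\Ric=\Ric$, so $\Delta_f|\Ric|\geq-\frac54|\Ric|$ outside a compact set. Outside a fixed compact set, the functions $\Psi=Ce^{-3f/4}+\delta f^{-3/2}$ satisfy $\Delta_f\Psi<-\frac54\Psi$. The maximum principle for $|\Ric|/\Psi$ gives $|\Ric|\leq Ce^{-3f/4}$ as $\delta\to0$. So $\Ric\in L^2(d\mu_f)$.

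Since $c_n>1$, Theorem \ref{theo-stab} applied to $\chi\Ric$, with cut-off functions $\chi\to1$, forces $\Ric=0$. Then $\nabla^2f=g/2$, and $M$ is Euclidean space.
\end{proof}

\section{Deformations}

In this section we fix $E=(M,g,V)\in\mathcal E(\gamma)$, where $\gamma$ is PIC or flat, and a sequence of cones $\gamma_i\to\gamma$.

\subsection{The linear operators}

Fix $\beta\in(0,1)$. For an integer $j\geq0$ and $b\geq0$, let $\B^j_b$ be the Banach space of tensors $k$ such that
\[
\|k\|_{j,b}:=\sup_{x\in M}f(x)^b\,\big\|(\varphi_t^*k)_t\big\|_{C^{j+\beta,(j+\beta)/2}(B(x,1)\times[1/2,1])}<\infty.
\]
These are parabolic H\"older norms along the flow $g(t)$, which has bounded geometry for $t\in[\frac14,1]$. The space $\B^j_b$ contains the smooth tensors with $|\nabla^lk|=O(r^{-2b-l})$ for all $l$.

Since $\partial_t\varphi_t^*k=-t^{-1}\varphi_t^*\Li_Vk$, the operator $\Delta_f$ maps $\B^{j+2}_b$ continuously to $\B^j_b$. After pulling back by $\varphi_t$ it becomes a heat operator with bounded coefficients. The interior parabolic Schauder estimates and self-similarity therefore give
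\begin{equation}\label{eq-schauder}
\|k\|_{j+2,b}\leq C\big(\|Lk\|_{j,b}+\sup f^b|k|\big),
\end{equation}
and likewise for $\Delta_f-\frac12$ in place of $L$.

\begin{lemma}\label{lem-iso}
For $b>0$, the operator $L$ on symmetric $2$-tensors and the operator $\Delta_f-\frac12$ on vector fields are isomorphisms $\B^{j+2}_b\to\B^j_b$.
\end{lemma}

\begin{proof}
Let $\phi=e^{-f/p}F^{1-1/p}$ if $E$ is PIC, and $\phi=e^{-f}$ if $E$ is Gaussian. By Proposition \ref{prop-key} and the concavity of geometric means, $(\Delta_f+2\lambda)\phi\leq-\phi$. Outside a compact set, $(\Delta_f+2\lambda)f^{-b}\leq-\frac b2f^{-b}$. So for large $A$, the function $\psi_b:=f^{-b}+A\phi$ is comparable to $f^{-b}$, and it satisfies
\[
(\Delta_f+2\lambda)\psi_b\leq-c\,\psi_b\quad\text{on }M
\]
for some $c>0$. On the other hand, $(\Delta_f+2\lambda)|k|\geq-|Lk|$ wherever $k\neq0$. Hence $c|k|\leq|Lk|$ at any positive interior maximum of $|k|/\psi_b$.

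It follows that the Dirichlet problems for $Lk=u$ on an exhaustion of $M$ are solvable, with $\sup f^b|k|\leq C\sup f^b|u|$. Passing to the limit and using \eqref{eq-schauder} gives surjectivity. Injectivity follows by considering $|k|/\psi_{b/2}$. For vector fields, use the barrier $f^{-b}+Ae^{-f}$.
\end{proof}

For a metric $\hat g$, let $W(\hat g)^c:=\hat g^{ab}(\hat\Gamma^c_{ab}-\Gamma^c_{ab})$ be the DeTurck field with respect to $g$, and put
\[
\mathcal Q(\hat g):=-2\Ric(\hat g)-\hat g+\Li_{V+W(\hat g)}\hat g.
\]
The usual expression of the Ricci--DeTurck operator gives
\begin{equation}\label{eq-Q}
\mathcal Q(g+k)=-Lk+\mathcal N(k),\qquad\mathcal N(k)=k\ast\nabla^2k+\nabla k\ast\nabla k+\Rm\ast k\ast k,
\end{equation}
where the coefficients of $\mathcal N$ are smooth functions of $k$. In particular, $V$ does not appear in $\mathcal N$.

\subsection{Existence of nearby expanders}

\begin{prop}\label{prop-open}
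If $\gamma$ is PIC, there are $E_i\in\mathcal E(\gamma_i)$, for $i$ large, with $E_i\to E$.
\end{prop}

\begin{proof}
Let $k_i=\chi(r)(\gamma_i-\gamma)$, where $\chi=0$ for $r\leq1$ and $\chi=1$ for $r\geq2$. Then $\Li_Vk_i-k_i$ is supported in $\{1\leq r\leq2\}$, and $|\nabla^lk_i|\leq o(1)f^{-l/2}$ as $i\to\infty$. Hence $\mathcal Q(g+k_i)\to0$ in $\B^j_1$. By \eqref{eq-Q}, Lemma \ref{lem-iso} and the contraction mapping theorem, there are $h_i$, tending to $0$ in every $\B^j_1$, such that $\hat g_i:=g+k_i+h_i$ solves $\mathcal Q(\hat g_i)=0$.

So $\hat g_i$ is an expanding soliton with vector field $\hat V_i:=V+W(\hat g_i)$. Since $\sup f|\Rm(\hat g_i)-\Rm(g)|\to0$, it is PIC for $i$ large.

\smallskip\noindent\emph{The soliton is gradient.} We drop the index $i$. Let $\mathcal D:=\hat\Delta+\hat\nabla_{\hat V}$. On functions, $\mathcal D=\hat g^{ab}\nabla_a\nabla_b+\nabla_V$, so $\mathcal Df-f$ is bounded. By exhaustion and the maximum principle, there is a bounded function $v$ such that $u:=f+v$ solves $\mathcal Du=u$. Its gradient $\nabla v$ is bounded, by the interior parabolic estimates.

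Write $\hat\nabla\hat V=\Ric(\hat g)+\frac12\Id+\omega$, with $\omega$ skew-symmetric. The contracted Bianchi identity gives $\hat\Delta\hat V=-\Ric(\hat g)(\hat V)$, so $\hat V$ solves
\[
\mathcal DY=\tfrac12Y+\omega(Y).
\]
Differentiating $\mathcal Du=u$ shows that $\hat\nabla u$ solves the same equation. Thus $Y:=\hat V-\hat\nabla u$ satisfies $\mathcal D|Y|^2\geq|Y|^2$. Moreover $Y$ is bounded, because $k_i(V,\cdot)=0$. For large $A$ we have $\mathcal D(f+A)<f+A$, so $|Y|^2/(f+A)$ has no positive maximum. Hence $\hat V=\hat\nabla u$.

\smallskip\noindent\emph{The soliton is asymptotic to $\gamma_i$.} The metrics $\hat g_i(t):=t\varphi_t^*\hat g_i$ solve the Ricci--DeTurck flow with background $g(t)$. On a compact subset of $\mathcal C$ and for small $t$,
\[
\hat g_i(t)=g(t)+\gamma_i-\gamma+t\varphi_t^*h_i,\qquad|\nabla^l(t\varphi_t^*h_i)|\leq o(1)\,t^{1-l/2}\quad(l\leq2).
\]
This solution has bounded second derivatives and smooth initial value $\gamma_i$. By parabolic regularity it is smooth up to $t=0$, with bounds independent of $i$. It therefore converges smoothly to $g(t)$ as $i\to\infty$.

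Let $\Theta_t$ be the flow of minus the DeTurck field of $\hat g_i(t)$, with $\Theta_0=\Id$. It is defined on $\{r\geq r_0\sqrt t\}$ for some $r_0$. By scaling, $\Theta_t=\varphi_t^{-1}\circ\Theta_1\circ\varphi_t$. Differentiating at $t=1$ gives $(\Theta_1)_*V=\hat V_i$. Moreover, $\Theta_t^*\hat g_i(t)$ is a Ricci flow which is smooth up to $t=0$, with initial value $\gamma_i$. So $\iota_i:=\iota\circ\Theta_1$, extended along the flow of $\hat V_i$, is the required embedding. Since $\Theta_t\to\Id$ smoothly as $i\to\infty$, we have $E_i\to E$.
\end{proof}

\subsection{Uniqueness of nearby expanders}

\begin{prop}\label{prop-loc}
If $E_i,E_i'\in\mathcal E(\gamma_i)$ both converge to $E$, then $E_i=E_i'$ for $i$ large.
\end{prop}

\begin{proof}
Pull everything back to $M$, obtaining $(g_i,V_i)$ and $(g_i',V_i')$. Then $|\nabla^l(g_i-g)|\leq o(1)f^{-l/2}$, and $V_i-V$ tends smoothly to $0$ and has support in a fixed compact set. The same holds for $(g_i',V_i')$. Since the cones agree, $g_i-g_i'\in\B^j_1$ for all $j$.

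We first fix the gauge. We look for a map $\Phi=\exp Z$, with $Z\in\B^{j+2}_{1/2}$ small, solving
\begin{equation}\label{eq-gauge}
\Delta_{g_i,g}\Phi+d\Phi(V_i)-V\circ\Phi=0,
\end{equation}
where $\Delta_{g_i,g}$ is the harmonic map Laplacian. The only term with unbounded coefficients is
\[
d\Phi(V)-V\circ\Phi=-\partial_t|_{t=1}\exp^{g(t)}(\varphi_t^*Z).
\]
This is a smooth function of $(Z,\Li_VZ)$ with bounded coefficients. So the left-hand side of \eqref{eq-gauge}, parallel transported back to the base point, defines a smooth map from a ball of $\B^{j+2}_{1/2}$ to $\B^j_{1/2}$, with bounds independent of $i$. Its value at $Z=0$ is $V_i-V-W(g_i)$, which tends to $0$. Its derivative at $Z=0$ converges to
\[
Z\mapsto\Delta Z+\Ric(Z)+[V,Z]=\Delta_fZ-\tfrac12Z.
\]
By Lemma \ref{lem-iso}, there are solutions $\Phi_i=\exp Z_i$ with $Z_i\to0$ in every $\B^j_{1/2}$. They are diffeomorphisms for $i$ large.

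Let $\hat g_i:=(\Phi_i)_*g_i$. Equation \eqref{eq-gauge} says that $(\Phi_i)_*V_i=V+W(\hat g_i)$, so $\mathcal Q(\hat g_i)=0$. Moreover, $\hat g_i-g_i\to0$ in $\B^2_{1/2}$. Define $\Phi_i'$ and $\hat g_i'$ in the same way. Then $k:=\hat g_i-\hat g_i'$ belongs to $\B^2_{1/2}$, while $\hat g_i-g$ and $\hat g_i'-g$ tend to $0$ in $\B^2_0$. By \eqref{eq-Q},
\[
\|Lk\|_{0,1/2}=\|\mathcal N(\hat g_i-g)-\mathcal N(\hat g_i'-g)\|_{0,1/2}\leq o(1)\|k\|_{2,1/2}.
\]
Lemma \ref{lem-iso} gives $k=0$ for $i$ large.

Thus $(\Phi_i')^{-1}\circ\Phi_i$ is an isometry from $g_i$ to $g_i'$ which maps $V_i$ to $V_i'$. Near infinity it commutes with dilations and moves points by $O(1/r)$. It is therefore the identity there, and so it intertwines the embeddings.
\end{proof}

\subsection{Proof of Theorem \ref{theo-class}}

Let $\gamma$ be PIC or flat. Propositions \ref{prop-cpt} and \ref{prop-loc} show that $\mathcal E(\gamma)$ is finite, and that
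\[
\limsup_i\#\mathcal E(\gamma_i)\leq\#\mathcal E(\gamma)\qquad\text{whenever }\gamma_i\to\gamma.
\]
If $\gamma$ is PIC, Proposition \ref{prop-open} and the uniqueness of limits give $\liminf_i\#\mathcal E(\gamma_i)\geq\#\mathcal E(\gamma)$. Hence $\#\mathcal E$ is locally constant on the space of PIC cones, and so is the set of diffeomorphism types which occur.

Up to a positive factor, the curvature operator of the cone over $(X,c^2g_X)$ is $(\Rm(g_X)-c^2\Id)\oplus0$. The operator $\Id\oplus0$ is PIC. So if $\gamma$ is WPIC, the cones over $c^2g_X$ are PIC for $c<1$, and $X\times\R$ is PIC.

By Hamilton \cite{H1} if $n=4$ and by Brendle \cite{Br} if $n\geq5$, the normalized Ricci flow of each component of $X$ preserves the latter condition and converges smoothly to a metric of constant positive curvature. We can therefore deform a PIC cone through PIC cones as follows. First shrink the link by a sufficiently small factor. Then follow the rescaled Ricci flow to its limit. Finally, dilate the link while its curvature stays larger than $1$. The path ends at a flat cone.

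By Proposition \ref{prop-flat}, $\#\mathcal E(\gamma)\leq1$, and $\mathcal E(\gamma)$ is empty unless $X$ is connected and simply connected. This proves (2).

If $X$ is connected and simply connected, the last part of the path consists of cones over round spheres of curvature larger than $1$. These are the asymptotic cones of Bryant's expanders on $\R^n$, which have nonnegative curvature operator (see \cite{De2}). So $\#\mathcal E(\gamma)=1$, and the expander is diffeomorphic to $\R^n$. If $\gamma$ is only WPIC, apply this to the cones over $c^2g_X$, let $c\to1$, and use Proposition \ref{prop-cpt}. This proves (1). \qed

\section{Back to the Ricci flow}

\begin{proof}[Proof of Theorem \ref{theo-flow}]
Put $\varrho:=\max\{r,\sqrt t\}$, with $r:=0$ outside $\mathcal C$.

\smallskip\noindent\emph{Geometry of the flow.} Apply pseudolocality at every scale of the cone, together with $|\Rm|\leq C/t$ and the derivative estimates. This gives $|\nabla^k\Rm|\leq C_k\varrho^{-2-k}$. On $\{r\geq\sqrt t\}$, the metric $g(t)$ is uniformly equivalent to $\gamma$, and $|\nabla^k(g(t)-\gamma)|\leq C_k\,t\,r^{-2-k}$. By the diameter assumption, the injectivity radius is at least $c\sqrt t$ and $\Omega_{\sqrt t}$ has volume at most $Ct^{n/2}$.

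We claim that the isotropic curvatures are at least $c\varrho^{-2}$. For $r\geq r_1\sqrt t$ with $r_1$ large, this holds because $\gamma$ is PIC. If it failed elsewhere, a limit of parabolic rescalings would be a WPIC flow which, at its final time, is PIC at some points but not at all of them. This contradicts the strong maximum principle. In particular, $F\geq c\varrho^{-2}$.

\smallskip\noindent\emph{A candidate potential.} Let $q:=\chi(r/\sqrt t)\,r^2/4$, with $\chi$ as in Proposition \ref{prop-open}. The function $(\partial_t-\Delta)q$ is bounded, and its derivatives of order $k$ are $O(t^{-k/2})$. Solve $(\partial_t-\Delta)v=-(\partial_t-\Delta)q$ with $v=0$ at time $\tau$, and let $\tau\to0$. We obtain a solution $u=q+v$ of the heat equation with $|v|\leq Ct$. By interior estimates, $|\nabla^2u|\leq C$. Moreover, $u$ is smooth up to $t=0$ on $\mathcal C$, with initial value $r^2/4$ and scale invariant bounds.

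Along a Ricci flow, both $\nabla^2u$ and $2t\Ric+g$ solve the Lichnerowicz heat equation. So does the bounded tensor
\[
h:=\nabla^2u-t\Ric-\tfrac12g.
\]
It vanishes on $\mathcal C$ at $t=0$, and by the equation so do all its time derivatives. Hence $|h|\leq C_k(t/\varrho^2)^k$ for every $k$.

\smallskip\noindent\emph{A monotone quantity.} We have $(\partial_t-\Delta)|h|\leq2\lambda|h|$ in the weak sense. The function $e:=|h|^pF^{1-p}$ is convex and homogeneous of degree one in $(|h|,F)$. So \eqref{eq-key} gives
\[
(\partial_t-\Delta)e\leq\Big(2p\lambda-(p-1)\frac{(\partial_t-\Delta)F}F\Big)e\leq R\,e.
\]
Since $\partial_td\mu=-R\,d\mu$ and $e$ decays faster than any power of $r$, the integral $\int_Me\,d\mu(g(t))$ is nonincreasing. By the bounds above, it is at most $Ct^{n/2+p-1}$, which tends to $0$ with $t$. Therefore $h\equiv0$.

Taking the trace and the divergence of $h=0$ gives $\Delta u=tR+n/2$ and $t\nabla R+2\Ric(\nabla u)=0$. Hence
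\[
\partial_t\nabla u=\nabla\Delta u+2\Ric(\nabla u)=0.
\]
The vector field $V:=\nabla u$ is thus independent of time, and it equals $\frac12r\partial_r$ on $\mathcal C$. Now $h=0$ reads $t\partial_tg=g-\Li_Vg$. So $g(t)$ is the self-similar flow of a WPIC expander asymptotic to $\gamma$, and Theorem \ref{theo-class} identifies it.
\end{proof}

\appendix
\section{Appendix}

\subsection{Identities on gradient Ricci solitons}
On a gradient Ricci soliton, $|\nabla f|^2+R-\epsilon f$ is constant, and
\begin{equation}\label{eq-id}
\Delta f=R+\frac{\epsilon n}2,\qquad\Delta_fR+\epsilon R+2|\Ric|^2=0,\qquad L\Ric=\epsilon\Ric.
\end{equation}

\subsection{Pseudolocality}
For every $v>0$ there is $\delta(n,v)>0$ with the following property \cite{Pe,CTY,Lu}. Consider a complete Ricci flow with bounded curvature. Suppose that, at the initial time, $|\Rm|\leq s^{-2}$ on a ball $B(x,s)$ of volume at least $vs^n$. Then $|\Rm|(x,\cdot)\leq(\delta s)^{-2}$ during a time $(\delta s)^2$. If the derivatives of the curvature are also bounded initially, Shi's local estimates hold up to the initial time \cite[Chapter 3]{MT}.

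\subsection{The strong maximum principle}
Along a WPIC Ricci flow, at any time later than the initial one, the set of $4$-frames with zero isotropic curvature is invariant under parallel transport \cite{BS}. The proof is local. In particular, if the metric at such a time is PIC at one point, it is PIC everywhere.

\begin{thebibliography}{DOS}

\bibitem[AC]{AC} G. Anderson and B. Chow, \emph{A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}, Calc. Var. PDE 23 (2005).

\bibitem[BC]{BC} R. Bamler and E. Chen, \emph{Degree theory for 4-dimensional asymptotically conical gradient expanding solitons}, arXiv:2305.03154.

\bibitem[Br]{Br} S. Brendle, \emph{A general convergence result for the Ricci flow in higher dimensions}, Duke Math. J. 145 (2008).

\bibitem[BS]{BS} S. Brendle and R. Schoen, \emph{Classification of manifolds with weakly $1/4$-pinched curvatures}, Acta Math. 200 (2008).

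\bibitem[CLL]{CLL} P.-Y. Chan, L. Lavoyer and M.-C. Lee, \emph{Weak stability of Ricci flow with almost WPIC1 curvature}, arXiv:2611.16910.

\bibitem[CLP]{CLP} P.-Y. Chan, M.-C. Lee and L. Peachey, \emph{Expanding Ricci solitons coming out of weakly PIC1 metric cones}, preprint (2024).

\bibitem[CTY]{CTY} A. Chau, L.-F. Tam and C. Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).

\bibitem[CDS]{CDS} R. Conlon, A. Deruelle and S. Sun, \emph{Classification results for expanding and shrinking gradient K\"ahler--Ricci solitons}, Geom. Topol. 28 (2024).

\bibitem[De1]{De1} A. Deruelle, \emph{Stability of non compact steady and expanding gradient Ricci solitons}, arXiv:1404.2390.

\bibitem[De2]{De2} A. Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016).

\bibitem[DOS]{DOS} A. Deruelle, T. Ozuch and F. Schulze, \emph{Non self-similar solutions to the Ricci flow coming out of metric cones}, arXiv:2611.16976.

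\bibitem[DSS]{DSS} A. Deruelle, F. Schulze and M. Simon, \emph{On the Hamilton--Lott conjecture in higher dimensions}, preprint (2024).

\bibitem[Ed]{Ed} J. Edmonds, \emph{Maximum matching and a polyhedron with $0,1$-vertices}, J. Res. Nat. Bur. Standards 69B (1965).

\bibitem[FLS]{FLS} L. Flower, M.-C. Lee and F. Schulze, \emph{Uniqueness of Ricci flows from singular initial data}, arXiv:2611.06814.

\bibitem[H1]{H1} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

\bibitem[H2]{H2} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem[H3]{H3} R. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. 5 (1997).

\bibitem[LT]{LT} L. Lavoyer and A. Thompson, \emph{Linear stability of steady and expanding K\"ahler--Ricci solitons}, arXiv:2609.21472.

\bibitem[LNW]{LNW} X. Li, L. Ni and K. Wang, \emph{Four-dimensional gradient shrinking solitons with positive isotropic curvature}, Int. Math. Res. Not. (2018).

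\bibitem[Lu]{Lu} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).

\bibitem[MT]{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monographs 3, 2007.

\bibitem[MW]{MW} O. Munteanu and J. Wang, \emph{Analysis of weighted Laplacian and applications to Ricci solitons}, Comm. Anal. Geom. 20 (2012).

\bibitem[Pe]{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[SS]{SS} F. Schulze and M. Simon, \emph{Expanding solitons with non-negative curvature operator coming out of cones}, Math. Z. 275 (2013).

\end{thebibliography}

\end{document}
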